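\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\def\bA{\mathbb{A}}
\def\bC{\mathbb{C}}
\def\bD{\mathbb{D}}
\def\bG{\mathbb{G}}
\def\bP{\mathbb{P}}
\def\bZ{\mathbb{Z}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\dbar{\bar\partial}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thmintro}{Theorem}
\newtheorem*{corintro}{Corollary}
\newtheorem*{conjintro}{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\title[Entire curves in families of special surfaces]{Campana's conjecture on entire curves for threefolds fibred in special surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

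\begin{document}

\begin{abstract}
We show that a projective threefold fibred over a curve in special surfaces is special if and only if it contains a dense entire curve. This settles Campana's conjecture on entire curves for threefolds of Kodaira dimension one. The main ingredient is a local-global principle over the field of meromorphic functions on an open Riemann surface, valid for all special surfaces and all torsors under abelian varieties.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Special varieties}\label{special}
Let $f\colon X\to B$ be a fibration from a smooth projective variety onto a smooth curve. For $b\in B$, let $m_b$ be the smallest multiplicity of a component of the fibre $f^*b$, and set
\[ \Delta_f:=\sum_{b\in B}\Big(1-\frac1{m_b}\Big)\,b .\]
The fibration is of general type if $\deg(K_B+\Delta_f)>0$. Campana \cite{Cam} extends this notion to rational fibrations over bases of any positive dimension, and calls $X$ \emph{special} if it has no fibration of general type. A smooth projective surface is special exactly in the following cases \cite[\S 3]{Cam}:
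\begin{itemize}
\item it is rational;
\item it has Kodaira dimension zero;
\item it is birationally ruled over an elliptic curve;
\item it has Kodaira dimension one and its Iitaka fibration is not of general type.
\end{itemize}

\begin{conjintro}[Campana {\cite[\S 9]{Cam}}]
A smooth complex projective variety is special if and only if it contains a dense entire curve.
\end{conjintro}

\subsection{Varieties spanned by groups}
Our constructions apply to the following class of varieties.

\begin{defn}\label{spanned}
A smooth connected variety $F$ over an algebraically closed field of characteristic zero is \emph{spanned by groups} if there exist
\begin{enumerate}
\item an \'etale morphism $q\colon V\to F$ with $V\neq\varnothing$,
\item finitely many smooth group schemes $G_i\to V$, and
\item morphisms $e_i\colon G_i\to F$ which restrict to $q$ on the unit section,
\end{enumerate}
such that the induced map $\bigoplus_i\Lie(G_i/V)\to q^*T_F$ is surjective.
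\end{defn}

Homogeneous spaces under algebraic groups, K3 surfaces and Enriques surfaces are examples, see section \ref{generalities}.

\subsection{The local-global principle}
Let $R$ be a connected non-compact Riemann surface and $\cM$ its field of meromorphic functions. For $p\in R$, let $\cM_p$ be the field of germs of meromorphic functions at $p$, with its valuation topology.

\begin{defn}
A smooth projective $\cM$-variety $F$ satisfies the \emph{local-global principle} if the following holds as soon as $F(\cM_p)\neq\varnothing$ for every $p\in R$. For every closed discrete subset $A\subset R$ and every choice of non-empty open subsets $U_a\subset F(\cM_a)$, $a\in A$, there is a point of $F(\cM)$ which lies in all the $U_a$.
\end{defn}

This combines the Hasse principle with weak approximation at a possibly infinite set of places.

\subsection{Main results}

\begin{thmintro}\label{main}
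Let $f\colon X\to B$ be a fibration from a smooth complex projective variety onto a smooth curve. Assume that its geometric generic fibre is a special surface or is spanned by groups. The following are equivalent:
\begin{enumerate}
\item $\deg(K_B+\Delta_f)\leq 0$;
\item $X$ contains an entire curve which is dense in the Euclidean topology;
\item $X$ contains a Zariski-dense entire curve;
\item the Kobayashi pseudodistance of $X$ vanishes identically.
\end{enumerate}
\end{thmintro}

\begin{corintro}
Campana's conjecture holds for every smooth projective threefold which is birational to a fibration in special surfaces over a curve. In particular, it holds for all threefolds of Kodaira dimension one, and for all Calabi--Yau threefolds fibred in K3 or abelian surfaces.
\end{corintro}

We do not prove the conjecture for the remaining threefolds, such as Calabi--Yau threefolds without a fibration. Theorem \ref{main} is deduced from the next result.

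\begin{thmintro}\label{local-global}
Let $F$ be a smooth projective geometrically connected $\cM$-variety. If, over an algebraic closure of $\cM$, $F$ is a special surface or is spanned by groups, then $F$ satisfies the local-global principle.
\end{thmintro}

The analytic work is contained in the following lifting theorem, which requires no properness assumption.

\begin{thmintro}\label{lifting}
Let $f\colon X\to Y$ be a morphism of complex algebraic varieties, with $Y$ irreducible, whose geometric generic fibre is smooth, connected and spanned by groups. There is a dense Zariski open subset $Y^\circ\subset Y$ with the following property.

Let $h\colon R\to Y$ be a holomorphic map whose image meets $Y^\circ$, and which lifts holomorphically to $X$ near every point of $R$. Let $L\subset R$ be a Runge compact set, $A\subset R$ a closed discrete set, and $\sigma_0$ a holomorphic lift of $h$ near $L\cup A$. Then $h$ has a holomorphic lift $R\to X$ which is as close as we wish to $\sigma_0$ on $L$, and which agrees with $\sigma_0$ to any prescribed finite order at each point of $A$.
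\end{thmintro}

\subsection{Earlier results}
Buzzard and Lu \cite{BL} determined which elliptic surfaces are dominated by $\bC^2$; their work contains Theorem \ref{main} for fibrations in elliptic curves. Campana and Winkelmann \cite{CW} constructed dense entire curves in rationally connected varieties. Sections of algebraic families of rationally connected varieties are provided by the theorem of Graber, Harris and Starr \cite{GHS}, and their approximation properties were studied by Benoist and Wittenberg \cite{BW}. Gromov's Oka principle \cite{Gro,For} gives holomorphic sections of submersions with dominating fibre sprays. The sprays available on a family of K3 surfaces come from elliptic curves. They are multivalued, defined only on a Zariski open set, and each of them moves points in a single direction.

The closest earlier result is due to Alarc\'on and Forstneri\v{c} \cite{AF}. They proved approximation and interpolation for maps from open Riemann surfaces to a \emph{fixed} manifold which is densely dominable by trees of entire curves. We borrow two ideas from them: cutting a collar into discs along transverse arcs, and treating the spanning directions one at a time. Here the target varies and degenerates. Constant maps are no longer available, and the family need not have a single section to start with. The patching in section \ref{preliminaries} is a variant of standard gluing techniques from Oka theory \cite{For}.

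\subsection{Conventions}
\begin{itemize}
\item A fibration is a proper surjective morphism with connected fibres. Group schemes are separated and of finite type.
\item A compact set $L\subset R$ is Runge if $R\setminus L$ has no relatively compact component. A compact domain is a compact subsurface with smooth boundary, not necessarily connected.
\item $|\cdot|$ is the maximum norm on $\bC^m$, and $\bD^m_r=\{|w|<r\}$. Forms on $R$ are measured with a fixed Hermitian metric.
\end{itemize}

\section{Preliminaries}\label{preliminaries}

In this section $\pi\colon Z\to R$ is a holomorphic map from a complex manifold of dimension $n+1$, equipped with a complete Riemannian metric. Note that $\pi$ is a submersion along the image of any local holomorphic section.

\subsection{Tubes}
Let $\sigma$ be a holomorphic section over an open set $W\subset R$. A \emph{tube} around $\sigma$ is a holomorphic open embedding $\Theta\colon W\times\bD^n_r\to Z$ over $R$ with $\Theta(\cdot,0)=\sigma$.

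\begin{lem}
A section which is holomorphic near a compact set $L$ has a tube over some neighbourhood of $L$.
\end{lem}
\begin{proof}
The image of the section is a Stein submanifold, so it has a Stein neighbourhood \cite{Siu}, on which we may assume that $\pi$ is a submersion. Vector bundles on an open Riemann surface are trivial. By Cartan's Theorem B, a frame of the vertical tangent bundle along the section extends to $n$ vertical holomorphic vector fields on this neighbourhood. The composition of their flows for small times is a tube.
\end{proof}

\subsection{Patching}
A \emph{family} over an open set $W\subset R$ is a smooth map $\Psi\colon W\times\bD^m_r\to Z$ over $R$, together with a smooth $\bC^m$-valued $(0,1)$-form $\mu(z,w)$ in the variable $z$, both holomorphic in $w$, such that
\[ \dbar_z\Psi=\partial_w\Psi\cdot\mu .\]
Its \emph{defect} is $\sup|\mu|$. The map $\partial_w\Psi$ is allowed to be degenerate, or very large.

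\begin{lem}\label{patching}
Let $L,D\subset R$ be compact, let $\Omega\Subset R$ be an open set containing $L\cap D$, and let $\Lambda\subset L$ be a finite set disjoint from $D\cup\overline\Omega$. Let $\Theta\colon W\times\bD^n_{2r}\to Z$ be a tube around a section $\sigma$, where $W\supset L\cup\overline\Omega$. For all integers $k,l\geq0$ and every $\epsilon>0$ there is $\delta>0$ with the following property.

Let $\Psi\colon W'\times\bD^n_r\times\bD^l_r\to Z$ be a family of defect less than $\delta$, over any open set $W'\supset D\cup\Omega$. Assume that
\[ \mu(z,u,v)=0\quad\text{and}\quad \dist\big(\Psi(z,u,v),\Theta(z,u)\big)<\delta\qquad\text{for } z\in\Omega .\]
Then there is a section $\sigma'$, holomorphic near $L\cup D$, such that
\begin{enumerate}
\item $\sigma'$ is $\epsilon$-close to $\sigma$ on $L\cup\Omega$ and has the same $k$-jets on $\Lambda$;
\item on $D\setminus\Omega$ one has $\sigma'(z)=\Psi(z,w(z))$ with $|w(z)|<\epsilon$.
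\end{enumerate}
\end{lem}

\begin{proof}
Choose disjoint relatively compact open neighbourhoods $N_0\subset W$ of $L\setminus\Omega$ and $N_1$ of $D\setminus\Omega$, with $\overline{N_1}\cap\Lambda=\varnothing$. Choose a smooth function $\chi\colon R\to[0,1]$ equal to $0$ on $N_0$ and to $1$ on $N_1$.

On the relatively compact set $N_0\cup\Omega\cup N_1$, the Cauchy--Green integral gives a bounded linear operator $T_0$ from bounded measurable $(0,1)$-forms to bounded continuous functions, with $\dbar T_0\varphi=\varphi$. Let $\eta\in\cO(R)$ vanish exactly on $\Lambda$, to order $k+1$. For forms vanishing outside $\Omega\cup N_1$, set $T\varphi=\eta\, T_0(\varphi/\eta)$. This is again a bounded solution operator. None of these choices depends on $\Psi$ or $W'$.

Write $w=(u,v)$. If $\delta$ is small, then over $\Omega$ we have $\Psi(z,w)=\Theta(z,u+e(z,w))$, where $e$ is holomorphic and tends to zero uniformly with $\delta$. Over $N=N_0\cup\Omega\cup(N_1\cap W')$, and for $|w|<r/2$, define
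\[
\Xi(z,w)=\begin{cases}\Theta(z,u)& z\in N_0,\\ \Theta\big(z,u+\chi(z)e(z,w)\big)& z\in\Omega,\\ \Psi(z,w)& z\in N_1\cap W'.\end{cases}
\]
This is a family. Its form $\mu'$ is $0$, $\big((1+\chi\,\partial_ue)^{-1}e\,\dbar\chi,\,0\big)$ and $\mu$ in the three respective cases. By Cauchy's estimates, both $\mu'$ and its Lipschitz constant in $w$ on $\{|w|\leq r/4\}$ tend to zero with $\delta$.

Fix a small $\epsilon'<\min(\epsilon,r/4)$, and extend forms on $N$ by zero. If $\delta$ is small enough, then $w\mapsto-T\mu'(\cdot,w)$ is a contraction of the space of continuous maps $w\colon N\to\bC^{n+l}$ with $\sup|w|\leq\epsilon'$. Its fixed point satisfies $\dbar w=-\mu'(\cdot,w)$, so it is smooth by elliptic regularity. The section $\sigma'(z)=\Xi(z,w(z))$ then satisfies
\[\dbar\sigma'=\partial_w\Xi\cdot(\mu'+\dbar w)=0 .\]
Near $\Lambda$, the map $w$ is the product of $\eta$ and a holomorphic map. Both assertions follow.
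\end{proof}

\subsection{Attaching arcs}
The following form of Mergelyan's theorem is well known, see \cite[Chapter 3]{For}. We include a proof.

\begin{lem}\label{arcs}
Let $\sigma$ be a holomorphic section near a compact set $L$, possibly empty. Let $\gamma\subset R$ be a smooth compact arc which meets $L$ at most in its endpoints, and over which $\pi$ is a submersion. Let $\varphi$ be a continuous section over $\gamma$, equal to $\sigma$ on $\gamma\cap L$. Then there are sections, holomorphic near $L\cup\gamma$, which are arbitrarily close to $\sigma$ on $L$ and to $\varphi$ on $\gamma$. They can be chosen to have the same $k$-jets as $\sigma$ on a given finite subset of $L\setminus\gamma$.
\end{lem}

\begin{proof}
We subdivide $\gamma$ and attach the pieces one after another, adjusting $\varphi$ slightly near the endpoints at each stage. We may thus assume that $\varphi(\gamma)$ lies in a chart $\bD^1_1\times\bD^n_1$ in which $\pi$ is the first projection.

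Let $\Omega$ be a union of small discs centred at the points of $\gamma\cap L$, so that $\overline\Omega\cup\gamma$ has connected complement in $\bC$. After a small change of $\varphi$, we have $\varphi=\sigma$ on $\gamma\cap\overline\Omega$. Take a tube $\Theta$ of small radius $2r$ around $\sigma$, and write it in the chart as $(z,\theta(z,u))$ for $z\in\overline\Omega$. Extend $\theta$ to $\gamma\setminus\Omega$ by
\[\theta(z,u)=\varphi(z)+\sum_i\lambda_i(z)\big(\theta(z_i,u)-\theta(z_i,0)\big).\]
Here the $z_i$ are the points of $\gamma\cap\partial\Omega$, and the $\lambda_i$ are continuous functions with values in $[0,1]$, with disjoint supports and with $\lambda_i(z_i)=1$. For small $r$ these values stay in the chart.

Truncate the Taylor series of $\theta$ in $u$ and apply the classical Mergelyan theorem to its coefficients. This approximates $\theta$ uniformly on $(\overline\Omega\cup\gamma)\times\overline{\bD^n_r}$ by polynomials. A good enough approximation defines a family of defect zero over a neighbourhood of $\overline\Omega\cup\gamma$. Lemma \ref{patching}, with $D=\gamma$, gives the result.
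\end{proof}

\section{Generalities on varieties spanned by groups}\label{generalities}

\subsection{Examples}
In this subsection the base field is algebraically closed of characteristic zero.

\begin{prop}\label{examples}
\begin{enumerate}
\item A homogeneous space under a connected algebraic group is spanned by groups.
\item Let $F'\to F$ be a dominant morphism between smooth connected varieties of the same dimension. If $F'$ is spanned by groups, so is $F$.
\item Smooth projective rational surfaces, and minimal surfaces of Kodaira dimension zero, are spanned by groups.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), take $V=F$ and let $e$ be the action. For (2), compose with $F'\to F$ and shrink $V$.

A smooth projective rational surface contains an open subset isomorphic to $\bA^2$. Bielliptic and Enriques surfaces are \'etale quotients of abelian and K3 surfaces respectively. It remains to treat a K3 surface $F$.

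By a theorem of Chen and Gounelas \cite{CG}, $F$ carries one-dimensional families of integral curves of geometric genus one with arbitrarily large self-intersection. Take two such families with different self-intersections. After normalizing and shrinking, we get smooth proper families $C_i\to T_i$ of genus one curves and generically finite morphisms $C_i\to F$, for $i=1,2$. Let $V_i\subset C_i$ be the \'etale locus, and let $V$ be a component of $V_1\times_FV_2$. With its tautological section, $G_i=C_i\times_{T_i}V$ is an elliptic curve over $V$, and it maps to $F$.

The images of the two Lie algebras are the tangent lines to the fibres of $V\to T_1$ and $V\to T_2$. If they coincided everywhere, these fibres would have common components, and the two families would have a common member. Hence they span the tangent space on a dense open subset of $V$.
\end{proof}

Let $C$ be a smooth projective curve and let $\Delta=\sum(1-1/m_c)\,c$, with positive integers $m_c$ almost all equal to $1$. Consider the Seifert bundle
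\begin{equation}\label{Seifert}
C^\sharp:=\Spec_C\bigoplus_{i\in\bZ}\cO_C\big(\lfloor i(K_C+\Delta)\rfloor\big).
\end{equation}
It is a Zariski locally trivial $\bG_m$-bundle outside $\supp\Delta$. If $\zeta$ is a local coordinate at $c$, then near $c$ the algebra is generated by the monomials $\zeta^a\tau^i$ with $m_ca+(m_c-1)i\geq0$, where $\tau$ is a variable of degree one. These exponents fill a half-plane of $\bZ^2$. Therefore $C^\sharp$ is smooth, and its fibre over $c$ is $m_c$ times a smooth curve.

\begin{prop}\label{Seifert spanned}
If $\deg(K_C+\Delta)\leq0$, then $C^\sharp$ is spanned by groups.
\end{prop}

\begin{proof}
If $C$ has genus one, then $\Delta=0$ and $C^\sharp=C\times\bG_m$. If $C=\bP^1$ and $\Delta$ has at most two points, then $C^\sharp$ contains $\bG_m^2$ as an open subset.

Otherwise $C=\bP^1$ and the multiplicities are $(2,2,m)$, $(2,3,3)$, $(2,3,4)$, $(2,3,5)$, $(2,3,6)$, $(2,4,4)$, $(3,3,3)$ or $(2,2,2,2)$. In each case there is a Galois cover $\tilde C\to C$ with ramification index $m_c$ over every $c$, where $\tilde C$ is $\bP^1$ or an elliptic curve. The divisor $K_C+\Delta$ pulls back to $K_{\tilde C}$. Hence $C^\sharp$ is dominated by the $\bG_m$-bundle associated with $K_{\tilde C}$, which is homogeneous. In all cases Proposition \ref{examples} applies.
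\end{proof}

\subsection{Sprays in families}

\begin{prop}\label{sprays}
Let $f\colon X\to Y$ be as in Theorem \ref{lifting}, with generic fibre of dimension $n$. There exist a smooth dense open subset $Y^\circ\subset Y$, a Zariski open subset $X^\circ\subset f^{-1}(Y^\circ)$, a finite \'etale cover $q\colon V\to X^\circ$ and holomorphic maps $s_1,\dots,s_n\colon V\times\bC\to X$ over $Y$ such that:
\begin{enumerate}
\item $f$ is smooth over $Y^\circ$, with irreducible fibres;
\item $X^\circ\to Y^\circ$ is a surjective, locally trivial topological fibration;
\item $s_j(\cdot,0)=q$, and the vectors $\partial_ts_j(\cdot,0)$ form a basis of $q^*T_{X/Y}$.
\end{enumerate}
\end{prop}

\begin{proof}
The first property holds over a dense open set. The data of Definition \ref{spanned} are defined over a finite extension of $\bC(Y)$. They spread out to an \'etale morphism $q\colon V\to f^{-1}(Y^\circ)$ with $V$ irreducible, smooth group schemes $G_i\to V$, and $Y$-morphisms $e_i\colon G_i\to X$.

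After shrinking $V$, there are sections $\xi_j$ of $\Lie(G_{i(j)}/V)$, for $1\leq j\leq n$, whose images form a basis of $q^*T_{X/Y}$. Using the exponential maps of the fibres of the $G_i$, set
\[ s_j(y,t)=e_{i(j)}\big(\exp(t\,\xi_j(y))\big).\]
This map is holomorphic, because it is obtained from the flow of a complete holomorphic vector field on $G_{i(j)}$.

Let $X^\circ$ be a non-empty open set over which $q$ is finite and surjective, and replace $V$ by $q^{-1}(X^\circ)$. A morphism of complex varieties is a locally trivial topological fibration over a dense Zariski open subset of its target \cite[Corollaire 5.1]{Ver}. So (2) holds after shrinking $Y^\circ$.
\end{proof}

\section{A Runge theorem for sections}

\subsection{Statement}\label{setting}
Let $\pi\colon Z\to R$ be as in section \ref{preliminaries}. Let $E\subset R$ be closed and discrete, and let $Z^\circ\subset\pi^{-1}(R\setminus E)$ be open. We make the following assumptions.
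\begin{enumerate}
\item[(a)] Over $R\setminus E$, the map $\pi$ is a submersion, and the complement of $Z^\circ$ is an analytic subset which is nowhere dense in each fibre.
\item[(b)] $Z^\circ\to R\setminus E$ is a locally trivial topological fibration with non-empty connected fibres.
\item[(c)] There are a finite unramified covering $q\colon V\to Z^\circ$ and holomorphic maps $s_1,\dots,s_n\colon V\times\bC\to Z$ over $R$, with $s_j(\cdot,0)=q$, such that the vectors $\partial_ts_j(\cdot,0)$ form a basis of the vertical tangent space at every point.
\end{enumerate}

\begin{thm}\label{Runge}
Assume in addition that $\pi$ has a holomorphic section near every point of $E$. Let $L\subset R$ be a Runge compact set, $A\subset R$ a closed discrete set, and $\sigma_0$ a holomorphic section near $L\cup A$. Then there is a holomorphic section over $R$ which is as close as we wish to $\sigma_0$ on $L$, and which agrees with $\sigma_0$ to any prescribed finite order at each point of $A$.
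\end{thm}

The proof occupies the rest of this section. Let $L\subset L'$ be compact and let $\Lambda$ be a finite subset of the interior of $L$. We say that a section $\sigma$, holomorphic near $L$, \emph{extends approximately to $L'$} if, for all $\epsilon>0$ and $k\geq0$, some section holomorphic near $L'$ is $\epsilon$-close to $\sigma$ on $L$ and has the same $k$-jets on $\Lambda$. The statements below hold for every $\Lambda$.

\subsection{Composed sprays}\label{composed}
For $t$ small, locally uniformly in $y\in V$, the point $s_j(y,t)$ lies in $Z^\circ$ and has a unique lift $\tilde s_j(y,t)\in V$ near $y$. For small $t=(t_1,\dots,t_n)$ we put
\[\tilde S(y,t)=\tilde s_n\big(\cdots\tilde s_2(\tilde s_1(y,t_1),t_2)\cdots,t_n\big),\qquad S=q\circ\tilde S .\]
Let $H\subset Z^\circ$ be compact. By (c), the inverse function theorem and the compactness of $q^{-1}(H)$, there are constants $c>0$ and $\rho=\rho(H)>0$ with the following properties.
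\begin{enumerate}
\item[(S1)] $\tilde S$ is holomorphic near $q^{-1}(H)\times\overline{\bD^n_c}$, and there the vertical differential of $y\mapsto S(y,t)$ is invertible.
\item[(S2)] Let $y\in q^{-1}(H)$, and let $x\in Z$ lie in the same fibre as $q(y)$, at distance less than $\rho$. Then $x=S(y,t)$ for a unique $t$ with $|t|<c/2$, and $t$ depends holomorphically on $(y,x)$.
\end{enumerate}

\subsection{Attaching a disc}
The composition $S(y,t)$ is only defined for small $t$, whereas polynomial approximation produces large values. However, one coordinate $t_j$ can be arbitrary if the earlier ones are small and the later ones vanish. In the next proof we arrange for this to be the case everywhere.

\begin{prop}\label{disc}
Let $\sigma$ be a holomorphic section near a compact set $L$. Let $D\subset R$ be a closed disc with piecewise smooth boundary such that $\alpha=L\cap D$ is a proper subarc of $\partial D$. Let $H\subset Z^\circ$ be compact. Assume that there is a holomorphic section $\tau$ over a simply connected open set $U\supset D$, with values in the interior of $H$, such that $\dist(\sigma,\tau)<\rho(H)$ on $\alpha$. Then $\sigma$ extends approximately to $L\cup D$.
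\end{prop}

\begin{proof}
We identify $U$ with a domain in $\bC$.

\smallskip
1. Choose a closed Jordan domain $C\subset U$ whose interior $\Omega$ contains $\alpha$, and a tube $\Theta$ of radius $2r$ around $\sigma$ near $L\cup C$. We take $C$ and $r$ so small that $C\cap\Lambda=\varnothing$ and $\dist(\Theta(z,u),\tau(z))<\rho$ on $C\times\overline{\bD^n_r}$. Given $\epsilon$ and $k$, let $\delta$ be the number provided by Lemma \ref{patching} with $l=n$. It suffices to construct a family $\Psi$ as in that lemma.

Since $C\not\subset D$, there are a closed Jordan domain $D'$ and an open Jordan domain $O\Subset U$ with
\[ D\subset \operatorname{int}D',\qquad D'\subset O,\qquad C\not\subset O .\]
If $Q\subset O\setminus C$ is compact, then the connected set $C$ lies in the unbounded component of $\bC\setminus Q$. So the polynomial hull $\widehat Q$ is disjoint from $C$, and $C\cup\widehat Q$ is polynomially convex.

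\smallskip
2. Lift $\tau$ to a map $\tilde\tau\colon U\to V$. By (S2),
\[\Theta(z,u)=S\big(\tilde\tau(z),t(z,u)\big),\]
where $t=(t_1,\dots,t_n)$ is holomorphic near $C\times\overline{\bD^n_r}$ and $|t|<c/2$.

Take a tube around $\tilde\tau$ in $V$, near $D'\cup C$, and rescale its parameter. We get a tube $y(z,v)$, defined for $|v|\leq r$, with values in $q^{-1}(H)$ and as close to $\tilde\tau(z)$ as we wish. We fix it, together with a number $\beta\in(0,c/2)$, so that
\begin{equation}\label{close}
\dist\big(S(y(z,v),t'),\Theta(z,u)\big)<\delta\quad\text{if } z\in C \text{ and } |t'-t(z,u)|<\beta .
\end{equation}
By (S1), the differential $J=\partial_v[S(y(z,v),t')]$ is invertible for $z\in D'\cup C$, $|v|\leq r$ and $|t'|\leq c$. Let $M$ be an upper bound for the norms of the vectors $J^{-1}\partial_{t_j}S$ on this compact set.

\smallskip
3. We construct, in turn for $j=1,\dots,n$, a cut-off function $\chi_j$, a polynomial $p_j(z,u)$, and compact sets $P_j,Q_j\subset O\setminus C$. We start with $P_0=Q_0=\varnothing$.

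First choose a smooth function $\chi_j\colon\bC\to[0,1]$ which vanishes near $P_{j-1}\cup Q_{j-1}$, and such that $Q_j:=\supp(1-\chi_j)$ is a compact subset of $O\setminus C$. Next apply the Oka--Weil theorem on $(C\cup\widehat{Q_j})\times\overline{\bD^n_r}$, to the function equal to $t_j$ near $C$ and to $0$ near $\widehat{Q_j}$. We obtain a polynomial $p_j$ such that, for $|u|\leq r$,
\begin{equation}\label{choice}
|p_j-t_j|<\beta\ \text{ on }C,\qquad |p_j|<c\ \text{ and }\ nM\,|p_j|\,|\dbar\chi_j|<\delta/2\ \text{ on }Q_j .
\end{equation}
Finally put
\[P_j=\Big\{z\in D' :\ \max_{|u|\leq r}|p_j(z,u)|\geq c\Big\}.\]
By \eqref{choice}, $P_j$ is disjoint from $C$ and from $Q_j$. For $i<j$ we have $P_i\cup Q_i\subset Q_j$. Hence the sets $P_j$ are pairwise disjoint, and on a neighbourhood of $P_j$ in $D'$ we have
\begin{equation}\label{near P}
|p_i|<c\ \ (i<j),\qquad \chi_i=1\ \ (i\leq j),\qquad \chi_i=0\ \ (i>j).
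\end{equation}

\smallskip
4. Let $W'=\operatorname{int}D'\cup\Omega$. For $z\in W'$ outside all the $P_j$, define
\[\Psi(z,u,v)=S\big(y(z,v),\,\chi_1p_1,\dots,\chi_np_n\big).\]
For $z\in W'$ near $P_j$, define
\[\Psi(z,u,v)=s_j\Big(\tilde S\big(y(z,v),\,p_1,\dots,p_{j-1},0,\dots,0\big),\,p_j\Big).\]
The second formula makes sense by \eqref{near P}, because $s_j$ is defined on all of $V\times\bC$. It is holomorphic in all the variables. Again by \eqref{near P}, the two formulas agree where both apply.

Thus $\Psi$ is a family over $W'$. Its form vanishes near the $P_j$, and elsewhere it is
\[\mu=\Big(0,\ \sum_{j=1}^n J^{-1}\partial_{t_j}S\cdot p_j\,\dbar\chi_j\Big).\]
By \eqref{choice}, the defect is less than $\delta$. Over $\Omega$ all the $\chi_j$ are equal to $1$, so $\mu=0$ there, and $\Psi$ is $\delta$-close to $\Theta$ by \eqref{close}. Lemma \ref{patching} completes the proof.
\end{proof}

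\subsection{Attaching a collar}

\begin{prop}\label{collar}
Let $L\subset\operatorname{int}L'$ be compact domains. Assume that $L'\setminus\operatorname{int}L$ is disjoint from $E$ and diffeomorphic to $\partial L\times[0,1]$, with $\partial L$ corresponding to $\partial L\times\{0\}$. Then every section $\sigma$ holomorphic near $L$ extends approximately to $L'$.
\end{prop}

\begin{proof}
We first reduce to the case where $\sigma(\partial L)\subset Z^\circ$. Let $\Theta$ be a tube around $\sigma$, let $\eta\in\cO(R)$ vanish exactly on $\Lambda$, to order $k+1$, and consider the sections $z\mapsto\Theta(z,\eta(z)a)$ for small $a\in\bC^n$. Near $\partial L$, the pairs $(z,a)$ which are not mapped to $Z^\circ$ form an analytic set. By (a), its fibres over $R$ have dimension at most $n-1$. Its part over $\partial L$ is therefore a countable union of manifolds of real dimension at most $2n-1$. So almost every small $a$ has the required property.

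By (b), $\sigma|_{\partial L}$ extends to a continuous section $\varphi$ of $Z^\circ$ over $\partial L\times[0,1]$. Let $H\subset Z^\circ$ be a compact neighbourhood of its image, and let $\rho=\rho(H)$.

For each $p\in\partial L$, apply Lemma \ref{arcs} to $\varphi$ on the arc $\{p\}\times[0,1]$ alone. We get a holomorphic section $\tau_p$ over a simply connected neighbourhood $U_p$ of this arc. After shrinking $U_p$, it takes values in the interior of $H$, and $\dist(\tau_p,\varphi)<\rho/2$ wherever both are defined. By compactness, we can cut each component of $\partial L$ into at least two closed arcs $I_i$, so that every disc $D_i=I_i\times[0,1]$ lies in some $U_{p_i}$. Let $\Gamma$ be the union of the transverse arcs $\partial I_i\times[0,1]$.

Lemma \ref{arcs} gives a section, holomorphic near $L\cup\Gamma$, which is close to $\sigma$ on $L$ and to $\varphi$ on $\Gamma$. We now attach $D_1,D_2,\dots$ in turn. The disc $D_i$ meets $L\cup\Gamma\cup D_1\cup\dots\cup D_{i-1}$ in the arc
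\[\alpha_i=(I_i\times\{0\})\cup(\partial I_i\times[0,1])\subset L\cup\Gamma .\]
If all the previous approximations are close enough, then on $\alpha_i$ the current section is within $\rho/2$ of $\varphi$, hence within $\rho$ of $\tau_{p_i}$. So Proposition \ref{disc} applies. After finitely many steps we reach $L'$.
\end{proof}

\subsection{End of the proof of Theorem \ref{Runge}}
Choose an exhaustion $L_0\subset L_1\subset\cdots$ of $R$ by Runge compact domains, with $L_i\subset\operatorname{int}L_{i+1}$ and with boundaries disjoint from $E\cup A$. We may assume that $L\subset L_0$ and that $\sigma_0$ is holomorphic near $L_0$.

Suppose that $\sigma_i$ is holomorphic near $L_i$ and has the prescribed jets on $A\cap L_i$. Add to $L_i$ finitely many small disjoint closed discs in $\operatorname{int}L_{i+1}\setminus L_i$: one around each point of $E\cup A$ in this set, and one in each component of $L_{i+1}$ which does not meet $L_i\cup E\cup A$. Call the result $L_i'$. It is again Runge. We extend $\sigma_i$ to the new discs by $\sigma_0$ near the points of $A$, and by arbitrary local sections elsewhere. These exist by assumption near $E$, and by (a) and (b) away from $E$.

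Every component of $L_{i+1}\setminus\operatorname{int}L_i'$ meets both $\partial L_i'$ and $\partial L_{i+1}$. Hence $L_{i+1}$ is obtained from $L_i'$ by attaching $1$-handles only. In other words, there is a finite union $\Gamma$ of disjoint smooth arcs, with endpoints on $\partial L_i'$, such that $L_{i+1}$ is obtained by adding a collar to any small regular neighbourhood of $L'_i\cup\Gamma$. Both $\Gamma$ and this collar are disjoint from $E\cup A$.

By (a) and (b), $\sigma_i$ extends continuously over $\Gamma$. By Lemma \ref{arcs} and Proposition \ref{collar}, it extends approximately to $L_{i+1}$, with $\Lambda=A\cap L_{i+1}$. We choose such an extension $\sigma_{i+1}$ which is $2^{-i-1}\epsilon$-close to $\sigma_i$ on $L_i$. Since the metric of $Z$ is complete, the sections $\sigma_i$ converge locally uniformly to a holomorphic section over $R$. It is $\epsilon$-close to $\sigma_0$ on $L$ and has the prescribed jets on $A$.\qed

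\section{Proofs of the main results}

\subsection{Proof of Theorem \ref{lifting}}
Let $Y^\circ$ be as in Proposition \ref{sprays}. Since $h(R)$ meets $Y^\circ$, the set $E=h^{-1}(Y\setminus Y^\circ)$ is closed and discrete. Let $Z_0$ be the closure of $(R\setminus E)\times_YX$ in $R\times X$. It is an analytic subset, smooth over $R\setminus E$. Let $Z\to Z_0$ be a resolution of singularities which is an isomorphism over the smooth locus \cite{BM}.

The graph of a holomorphic lift of $h$ over an open subset of $R$ lies in $Z_0$. It lifts uniquely to $Z$, because $Z\to Z_0$ is a proper modification and $R$ is a smooth curve. So lifts of $h$ correspond to sections of $Z\to R$. The pull-backs of $X^\circ$, $V$ and the $s_j$ satisfy the assumptions (a), (b) and (c) of section \ref{setting}. It remains to apply Theorem \ref{Runge} and to project to $X$.\qed

\subsection{Integral points}
Let $F$ be a smooth quasi-projective $\cM$-variety which is geometrically connected and geometrically spanned by groups. These data are defined over a subfield of $\cM$ which is finitely generated over $\bC$. Write this subfield as $\bC(Y)$ with $Y$ projective. Its inclusion in $\cM$ corresponds to a holomorphic map $h\colon R\to Y$ with Zariski-dense image.

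Let $X\to Y_1$ be a smooth surjective quasi-projective model of $F$ over a dense open subset $Y_1\subset Y$. A point of $F(\cM)$ is \emph{integral} at $p\in h^{-1}(Y_1)$ if it defines a holomorphic lift of $h$ to $X$ near $p$.

\begin{prop}\label{strong}
Let $A\subset R$ be a closed discrete set containing $h^{-1}(Y\setminus Y_1)$, and let $U_a\subset F(\cM_a)$, $a\in A$, be non-empty open sets. Then there is a point of $F(\cM)$ which lies in every $U_a$ and is integral outside $A$.
\end{prop}

\begin{proof}
Write $X=\overline X\setminus D$, where $\overline X$ is projective over $Y$ and $D$ is an effective Cartier divisor. Let $X'$ be the total space of the line bundle $\cO(-D)$. Pairing with the canonical section of $\cO(D)$ gives a morphism $X'\to Y\times\bA^1$. Over $Y\times\bG_m$ it is identified with $X\times\bG_m\to Y\times\bG_m$, so Theorem \ref{lifting} applies to it.

Choose $x_a\in U_a$. By properness, $x_a$ defines a germ $\sigma_a$ of holomorphic lift of $h$ to $\overline X$ at $a$, whose image is not contained in $D$. Let $\eta\in\cO(R)$ vanish exactly on $A$, with $\ord_a\eta\geq\ord_a\sigma_a^*D$ for all $a$. Since $h(R)$ is Zariski-dense, we can multiply $\eta$ by a constant so that the image of $(h,\eta)$ meets the open set given by Theorem \ref{lifting}.

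Near $a\in A$, the map $(h,\eta)$ has a lift to $X'$ which projects to $\sigma_a$. Near any other point it has a lift because $X\to Y_1$ is smooth and surjective. So there is a global lift, whose projection to $\overline X$ agrees with each $\sigma_a$ to an order as high as we wish. This projection lies in $X$ wherever $\eta\neq0$. It defines the required point of $F(\cM)$.
\end{proof}

\subsection{Proof of Theorem \ref{local-global}}
Assume that $F(\cM_p)\neq\varnothing$ for every $p$. We may then replace $A$ by any larger closed discrete set, and in particular assume that $A\neq\varnothing$. If $F$ is geometrically spanned by groups, the result follows from Proposition \ref{strong}.

The fields $\cM_p$ are henselian. Hence smooth morphisms induce open maps on $\cM_p$-points, and non-empty open subsets of $F(\cM_p)$ are Zariski-dense. Together with the Lang--Nishimura lemma, this shows that the local-global principle is a birational invariant of smooth projective varieties. The minimal model of a surface of Kodaira dimension zero is unique, so it is defined over the base field. By Proposition \ref{examples}, the theorem therefore holds for geometrically rational surfaces and for surfaces of Kodaira dimension zero.

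In the two remaining cases of section \ref{special}, let $g\colon F\to C$ be the Albanese or the Iitaka fibration. It is defined over $\cM$, its smooth fibres have genus at most one, and $\deg(K_C+\Delta_g)\leq0$. Let $C^\circ\subset C$ be the open set over which $g$ is smooth. Let $C^\sharp$ be the surface \eqref{Seifert} associated with $(C,\Delta_g)$. It is defined over $\cM$, and it is geometrically spanned by groups by Proposition \ref{Seifert spanned}.

\smallskip
1. Spread out $F$, $C$, $C^\sharp$ and the morphisms between them to smooth surjective models $\mathcal F$, $\mathcal C$, $\mathcal C^\sharp$ over a smooth variety $Y_1$, as in the previous subsection. After shrinking $Y_1$, the support of $\Delta_g$ is \'etale over $Y_1$, and we may assume the following. Near every point $c\in\mathcal C$ there are analytic coordinates $(y,\zeta)$, with $y$ coming from $Y_1$, and an integer $m=m_c\geq1$, such that
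\begin{itemize}
\item the pull-back of $\zeta$ to $\mathcal C^\sharp$ is an $m$-th power near every point over $c$;
\item near some point of $\mathcal F$ over $c$, the map $g$ is $(y,x_1,x_2)\mapsto(y,x_1^m)$.
\end{itemize}
For the second property, take a general point of a component of multiplicity $m$ of the fibre. Consequently, a germ of holomorphic curve in $\mathcal C$ which lifts to $\mathcal C^\sharp$ also lifts to $\mathcal F$. We enlarge $A$ so that it contains $h^{-1}(Y\setminus Y_1)$.

\smallskip
2. Shrink each $U_a$ so that it lies over $C^\circ$. Then $g(U_a)$ is open in $C^\circ(\cM_a)$. Its preimage in $C^\sharp(\cM_a)$ is open and non-empty, because $C^\sharp$ is a Zariski locally trivial bundle over $C^\circ$. By Proposition \ref{strong}, some point of $C^\sharp(\cM)$ lies in all these preimages and is integral outside $A$. Let $x\in C^\circ(\cM)$ be its image.

\smallskip
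3. The fibre $F_x$ is a smooth projective curve of genus at most one over $\cM$, so it is geometrically homogeneous. By step 2, $F_x(\cM_a)$ meets $U_a$ for every $a\in A$. By step 1, $F_x(\cM_p)\neq\varnothing$ for every $p\notin A$. The local-global principle for $F_x$, which we have already proved, gives a point of $F_x(\cM)\subset F(\cM)$ lying in every $U_a$.\qed

\subsection{Proof of Theorem \ref{main}}
Clearly (2) implies (3). It also implies (4), since the Kobayashi pseudodistance is continuous and vanishes along entire curves.

Suppose that $\deg(K_B+\Delta_f)>0$. Then $B$ carries a metric of curvature $-1$ with cone angle $2\pi/m_b$ at each point $b$. If $\psi$ is a holomorphic disc in $X$ and $f\circ\psi$ is not constant, then $f\circ\psi$ takes each value $b$ with multiplicity at least $m_b$. The Ahlfors--Schwarz lemma therefore applies to the pull-back of the metric. So the Kobayashi pseudodistance of $X$ is positive between points of distinct fibres, and every entire curve lies in a fibre. Hence each of (3) and (4) implies (1).

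Now assume (1). There is a holomorphic map $h_0\colon\bC\to B$, omitting at most one point, which takes each value $b$ only with multiplicities divisible by $m_b$:
\begin{itemize}
\item if $B$ is elliptic, take the universal covering;
\item if $B=\bP^1$ and $\supp\Delta_f\subset\{0,\infty\}$, take $z\mapsto z^{m_0}$;
\item in the other cases, compose the cover $\tilde C\to B$ from the proof of Proposition \ref{Seifert spanned} with the inclusion $\bC\subset\bP^1$ or with the universal covering of $\tilde C$.
\end{itemize}
Put $h=h_0\circ\sin$. This map has the same properties, and its non-empty fibres are infinite.

At a general point of a component of multiplicity $m_b$ of $f^*b$, the map $f$ is given by $x_1^{m_b}$ in local coordinates. So $h$ lifts to $X$ near every point of $\bC$. Take $R=\bC$, and let $F$ be the base change of the generic fibre of $f$ along $h^*\colon\bC(B)\to\cM$. Its $\cM$-points and $\cM_p$-points are the global and local lifts of $h$. In particular $F(\cM_p)\neq\varnothing$ for all $p$.

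Let $(x_i)$ be a dense sequence in $X$, contained in smooth fibres over $h(\bC)$. Choose distinct points $a_i\to\infty$ with $h(a_i)=f(x_i)$. The local lifts which send $a_i$ to $x_i$ form a non-empty open subset of $F(\cM_{a_i})$. By Theorem \ref{local-global}, there is an entire curve through all the $x_i$. This proves (2).\qed

\subsection{Proof of the Corollary}
Being special and containing a dense entire curve are birational invariants of smooth projective varieties. So we may assume that $f\colon X\to B$ is a fibration whose general fibre is a special surface.

If $X$ is special, then $f$ is not of general type, and Theorem \ref{main} gives a dense entire curve. If $X$ is not special, it has a fibration of general type. Such a fibration contracts the fibres of any fibration with special general fibre \cite[\S 2]{Cam}. Since $B$ is a curve, it is birationally equivalent to $f$. Thus $\deg(K_B+\Delta_f)>0$, and $X$ contains no dense entire curve.

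Finally, the Iitaka fibration of a threefold of Kodaira dimension one has a curve as its base and surfaces of Kodaira dimension zero as its general fibres. These surfaces, like K3 and abelian surfaces, are special.\qed

\end{document}
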